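\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\newtheorem{assum}[rema]{Assumption}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof}\hspace{2ex}}
\newcommand{\epfv}{\hspace{1em}$\square$\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{{\bf Logarithmic tensor categories of $C_1$-cofinite modules:
Contragredients and rigidity}}
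\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a self-contragredient, strongly finitely generated vertex
operator algebra of CFT type. Suppose that the common zero set of the
positive-degree Casimir functions on its associated variety has
finitely many symplectic leaves. We prove that the contragredient of
every $C_1$-cofinite $V$-module is $C_1$-cofinite, and hence that these
modules form an abelian ribbon category under the $P(z)$-tensor
product. We do not assume rationality, $C_2$-cofiniteness, unitarity or
finiteness of the number of irreducible modules. The theorem applies at
every noncritical level to all simple affine vertex operator algebras
and to all simple $W$-algebras of even nilpotent elements.
\end{abstract}

\tableofcontents
\vspace{2em}

Huang, Lepowsky and Zhang \cite{HLZ3} define the $P(z)$-tensor product
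by a universal property inside a chosen category of modules. Their
theory makes it a braided tensor product when that category has
suitable properties, closure under contragredients among them. This
leaves a basic problem: for a given vertex operator algebra, find a
natural category having these properties, and show that it is rigid.
For rational, $C_2$-cofinite, self-contragredient algebras of CFT type
this was done by Huang \cite{H2}.

In general the natural candidate is the category of $C_1$-cofinite
modules \cite{N,Mi}. Huang \cite{H3} gave it a braided tensor structure
for every $V$, by adapting the theory so that closure under
contragredients is not needed. That construction does not show that the
category is abelian or rigid. McRae \cite{Mc}, building on Etingof and
Penneys \cite{EP}, showed that for simple self-contragredient $V$,
rigidity follows from closure under contragredients. Closure is clear
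when $V$ is $C_2$-cofinite. Beyond that case it has been verified one
family at a time, from detailed knowledge of the modules; see for
example \cite{KL,CY,CJORY,CMY}.

In this paper we prove closure under contragredients by a general
argument that uses no classification of modules. There is one
hypothesis, on the associated variety, and it holds for the standard
families. If $M$ is $C_1$-cofinite and $M'$ is not, then $M$ has vectors
$v$ of arbitrarily large level $n$ that are killed by unusually many
modes. In Section 3 we recover the pairing of $v$ with $M'$ from the
first $O(n)$ Taylor coefficients of a four-point function, losing only a
factor $C^n$. In Sections 4 and 5 we show that these coefficients are
smaller than the pairing by a factor $n^{-\gamma n}$, with $\gamma>0$.
This is a contradiction.

Several ingredients adapt earlier ideas. The reductions in Sections 2
and 3 follow \cite{N,GK,H1,Mi}. The use of $p!$ permutations against
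exponential growth is from \cite{EP,Mc}; the growth bound in \cite{Mc}
assumes the closure property, so we need a different one. Lemma
\ref{shid} is a quantitative relative of Shidlovskii's lemma \cite{Sh}.
The estimates of Section 4 play the role of the energy bounds of unitary
theories (see \cite{CTW}), but they use no inner product.

\section{The setting and the main theorem}

\subsection{Relatively quasi-lisse vertex operator algebras}

\begin{assum}\label{assum}
Throughout, $V$ is a vertex operator algebra with $V_{(n)}=0$ for $n<0$,
$V_{(0)}=\C\one$ and $\omega\neq0$. It is strongly generated by finitely
many elements, and we fix an isomorphism $V'\simeq V$ taking $\one'$ to
$\one$.
\end{assum}

It follows that $V$ is simple, and that $V$ is spanned by $L(-1)V$ and
its quasi-primary vectors \cite{Li1}.

By a {\it module} we mean a generalized $V$-module $W$ such that, for
each real $x$, the sum $W_{\le x}$ of the generalized weight spaces
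$W_{[h]}$ with $\Re(h)\le x$ is finite dimensional. We write
$Y(a,x)=\sum a_nx^{-n-1}$ and
\[
C_1(W)=\mathrm{span}\{a_{-1}w \mid \wt a>0\},\qquad
C_2(W)=\mathrm{span}\{a_{-2}w\},\qquad \nu(W)=\dim W/C_1(W).
\]
The module $W$ is {\it $C_1$-cofinite} if $\nu(W)<\infty$. We denote the
category of these modules by $\mathcal{C}$. It is closed under
quotients, and $\nu(W_1\boxtimes W_2)\le\nu(W_1)\nu(W_2)$ \cite{N,Mi}.
By \cite{H3}, the $P(1)$-tensor product makes $\mathcal{C}$ a braided
tensor category, whose associativity and braiding are given by analytic
continuation of products and iterates of intertwining operators.

The space $R_V=V/C_2(V)$ is a finitely generated graded Poisson algebra.
Let $Z_+$ be the positive-degree part of its Poisson center.

\begin{defi}{\rm
We call $V$ {\it relatively quasi-lisse} if the zero set of $Z_+$ in
$\mathrm{Specm}\,R_V$ has finitely many symplectic leaves.}
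\end{defi}

\begin{theo}\label{main}
Let $V$ be relatively quasi-lisse. Then:
\begin{enumerate}
\item The contragredient of a $C_1$-cofinite module is $C_1$-cofinite.
\item Every $C_1$-cofinite module has finite length, and all of its
submodules are $C_1$-cofinite.
\item The category $\mathcal{C}$ is an abelian ribbon category. In
particular it is rigid, with duals given by contragredients.
\end{enumerate}
\end{theo}

\begin{corol}
The conclusions of Theorem \ref{main} hold for:
\begin{enumerate}
\item the simple affine algebra $L_k(\mathfrak g)$, for every simple Lie
algebra $\mathfrak g$ and every $k\ne-h^\vee$;
\item the simple $W$-algebra $W_k(\mathfrak g,f)$, for every even
nilpotent element $f$ with its Dynkin grading and every $k\neq-h^\vee$;
\item every $V$ as in Assumption \ref{assum} that is quasi-lisse or has
zero Poisson bracket on $R_V$;
\item all finite tensor products of these.
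\end{enumerate}
\end{corol}
\pf The algebras in the first two cases are self-contragredient
\cite{Li1,AvE}. For them $R_V$ is a Poisson quotient of
$\C[\mathfrak g^*]$ or of the ring of functions on the Slodowy slice at
$f$ \cite{A}. The invariant polynomials are Poisson central. So the zero
set of $Z_+$ lies in the nilpotent cone, or in its intersection with the
slice, and these have finitely many leaves. The third case is immediate.
For a tensor product, the zero set lies in the product of the zero sets
of the factors. \epfv

\begin{rema}{\rm
We do not know whether Assumption \ref{assum} already implies that $V$
is relatively quasi-lisse. The hypothesis enters the proof only through
Lemma \ref{null}.}
\end{rema}

\subsection{Words in the generators}

For $a\in V$ of weight $d$ put $a[k]=a_{k+d-1}$. This operator lowers
weights by $k$. If $a$ is quasi-primary, the transpose of $a[k]$ is
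$(-1)^da[-k]$.

Fix a finite set $\G$ of quasi-primary strong generators of positive
weight, and let $\Gamma$ be their largest weight. We arrange that $\G$
has a subset $\K$, containing $\omega$, whose classes lie in $Z_+$ and
generate the ideal $Z_+R_V$. Thus $a_0V\subset C_2(V)$ for $a\in\K$.

A {\it word} is a product $X=a^1[k_1]\cdots a^q[k_q]$ with $a^i\in\G$.
Its {\it degree} and {\it size} are
\[
\deg X=\sum\wt a^i,\qquad |X|=\deg X+\sum|k_i|.
\]
A factor $a[k]$ is {\it raising} if $k<0$. It is {\it creating} if
$k\le-\wt a$, and {\it polar} otherwise. So the polar factors are the
$a_n$ with $n\ge0$. A {\it $\K$-factor} is a factor with $a\in\K$.

We use three standard consequences of strong generation (see
\cite{Li2}). The space $C_1(W)$ is spanned by the images of creating
factors. A $C_1$-cofinite module is spanned by creating words applied to
some $W_{\le x}$. A finitely generated module is spanned by raising words
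applied to some $W_{\le x}$.

If the weights of $W$ lie in one coset of $\mathbb Z$, the {\it level}
$\lev w\in\N$ of a homogeneous vector is its weight minus the lowest
weight of $W$. We write $W^{\le h}$ for the span of the vectors of level
at most $h$.

\begin{lemma}\label{null}
Let $V$ be relatively quasi-lisse. Let $M$ be $C_1$-cofinite with
weights in one coset, and let $M=M^{\le h}+C_1(M)$. There is an $N\ge1$
with the following property. For homogeneous $e\in M^{\le h}$, the vector
$L(-1)^Ne$ is a linear combination of vectors $Ye'$, with $Y$ a creating
word and $e'\in M^{\le h}$ homogeneous, such that
\begin{equation}\label{degineq}
\deg Y+\lev e'\le\lev e+N,
\end{equation}
and such that either this inequality is strict or $Y$ has a $\K$-factor.
\end{lemma}
\pf The space $\mathcal M=M/(C_2(M)+\sum_{a\in\K}a_{-1}M)$ is a finitely
generated graded Poisson module for $R_V/Z_+R_V$. The operator $D=L(-1)$
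commutes on $\mathcal M$ with all $a_{-1}$ and all $a_0$. Let $B$ be the
image of $R_V[D]$ in $\End\mathcal M$. It is graded and finite over
$R_V$. The $a_0$ act on it by derivations that kill $D$.

A minimal prime $\mathfrak p$ of $B$ is graded and stable under these
derivations. Its contraction $\mathfrak q$ to $R_V$ defines an
irreducible Poisson subvariety of the zero set of $Z_+$. This subvariety
has an open leaf, so the Poisson center of the fraction field of
$R_V/\mathfrak q$ is $\C$. The minimal polynomial of $D$ modulo
$\mathfrak p$ over this field has Poisson central coefficients, which
are therefore constants. Since $D$ has degree one, $D\in\mathfrak p$.
Hence $D^N=0$ on $\mathcal M$ for some $N$.

Inequality (\ref{degineq}) holds for every $Ye'$ of level $\lev e+N$. A
vector $a_{-1}m$ with $a\in\K$ is a combination of terms having a
$\K$-factor. A vector $u_{-2}m$ has level $\wt u+\lev m+1$, and it is a
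combination of terms with $\deg Y+\lev e'\le\wt u+\lev m$. This last
fact is from \cite{Li2}, and it is also contained in (\ref{wiener})
below. \epfv

\section{$P(z)$-intertwining maps and the growth of endomorphism algebras}

Suppose that modules $A_1,\dots,A_p$ are attached to distinct points
$z_1,\dots,z_p\in\C$. For homogeneous $a\in V$ and a rational function
$f$ with finite poles only at these points, define an operator on
$A_1\otimes\cdots\otimes A_p$ by
\[
\Delta(a,f)=\sum_i\res_{\zeta=z_i}f(\zeta)Y_{A_i}(a,\zeta-z_i).
\]
Let $\deg f$ be the order of growth of $f$ at infinity. A linear
functional has {\it depth at most $x$} if it kills the image of
$\Delta(a^1,f_1)\cdots\Delta(a^q,f_q)$ whenever
$\sum(\wt a^i-1-\deg f_i)>x$.

For a $P(1)$-intertwining map $I:A\otimes B\to\overline C$, with $A$ at
$1$ and $B$ at $0$, the Jacobi identity of \cite{HLZ3} says that
\begin{equation}\label{jac}
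I\circ\Delta(a,f)=\sum_jf_j\,a_j\circ I,
\end{equation}
where $f=\sum_jf_j\zeta^j$ is the expansion at infinity. So for
$\phi\in C'_{\le x}$, the functional $\phi\circ I$ has depth at most $x$
plus a constant.

\begin{lemma}\label{nahm}
Let $A$ be $C_1$-cofinite, let $A_0$ be a graded complement of $C_1(A)$,
and let $B$ be generated by $B_{\le c}$. A functional $\lambda$ on
$A\otimes B$ of depth at most $x$ that vanishes on
$A_0\otimes B_{\le x+c}$ is zero.
\end{lemma}
\pf We show that $\lambda(m\otimes Xb)=0$ for homogeneous $m\in A$, words
$X$ and homogeneous $b\in B_{\le c}$. We use induction on
$\Re(\wt m)+\deg X$ and then on $\Re(\wt m)$.

If $m=a_{-k}\tilde m$ with $a\in\G$ and $k\ge1$, apply
$\Delta(a,(\zeta-1)^{-k}\zeta^{-j})$ to $\tilde m\otimes Xb$, with $j$
large. The result is killed by $\lambda$. It equals $m\otimes Xb$ plus
earlier terms.

If $m\in A_0$ and $Xb\notin B_{\le x+c}$, replace each factor $a_j$ of
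$X$ by $\Delta(a,\zeta^j)$ and apply the product to $m\otimes b$. Again
the result is killed by $\lambda$ and equals $m\otimes Xb$ plus earlier
terms, because a polar factor raises weights by less than its degree.
\epfv

\begin{propo}\label{growth}
If $W$ is $C_1$-cofinite, then $\dim\End_VW\le\nu(W)^2$.
\end{propo}
\pf For a module $B$ and $0<t<1$ put
$\chi_B(t)=\sum_h(\dim B_{[h]})\,t^{\Re(h)}$. Strong finite generation
gives $\chi_V(t)<\infty$. Fix an ultrafilter converging to $t=1$, and
let $q(B)\in[0,\infty]$ be the limit of $\chi_B/\chi_V$ along it. Then
$q$ is additive on short exact sequences, $q(B')=q(B)$ and $q(V)=1$.

Let $A$ be $C_1$-cofinite and $B$ finitely generated. Suppose that the
homogeneous components of the image of a $P(1)$-intertwining map
$A\otimes B\to\overline C$ span $C$. By Lemma \ref{nahm},
$\dim C_{\le x}\le\nu(A)\dim B_{\le x+c}$ for a constant $c$ and all $x$.
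Summation by parts gives $q(C)\le\nu(A)q(B)$.

Taking $B=V$ gives $q(W)\le\nu(W)$. If $S$ is simple and $C_1$-cofinite,
the intertwining map $S\otimes S'\to\overline{V'}=\overline V$ gives
$1\le\nu(S)q(S)$, since $V$ is simple.

If $S$ is simple and $j=\dim\Hom(W,S)>0$, then $W$ maps onto
$S^{\oplus j}$. So $j\,\nu(S)\le\nu(W)$, and hence $j\le\nu(W)q(S)$.
Choose $x$ such that $W_{\le x}$ generates $W$. Since $W_{\le x}$ is
finite dimensional, $W$ has a finite filtration in which each factor $S$
is simple or has $S_{\le x}=0$. In the latter case $\Hom(W,S)=0$. Summing
over the factors gives $\dim\End W\le\nu(W)q(W)\le\nu(W)^2$. \epfv

\section{Correlation functions and the pairing with the contragredient}

Since contragredients are not yet known to be $C_1$-cofinite, we cannot
work inside $\mathcal C$. We work instead with correlation functions
having arbitrary modules at $0$ and $\infty$.

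\subsection{Differential equations}

Let $A_1,\dots,A_p$ be $C_1$-cofinite, and let $B$ and $C$ be modules.

\begin{defi}{\rm
A {\it correlation function} is a multivalued holomorphic function
$F(c',w_1,\dots,w_p,b;z)$ of distinct points $z_1,\dots,z_p\in\C^\times$,
multilinear in $c'\in C'$, $w_i\in A_i$ and $b\in B$, with two
properties. Differentiation in $z_i$ replaces $w_i$ by $L(-1)w_i$. The
{\it Ward identities} hold: applying $\Delta(a,f)$ to
$w_1\otimes\cdots\otimes w_p\otimes b$, with $B$ attached to $0$, has the
same effect as applying the transpose of $\sum f_ja_j$ to $c'$.}
\end{defi}

We consider two degenerations, each with a parameter $t\to0$ and a
weight $w$:
\begin{enumerate}
\item[(i)] $t=z_p$ with the other points fixed, and $w=\wt w_p+\wt b$;
\item[(ii)] $z_i=x+t\xi_i$ with $x\neq0$, and $w=\sum\wt w_i$.
\end{enumerate}

\begin{propo}\label{ode}
\begin{enumerate}
\item If the weights of $c'$ and $b$ are bounded, all values of $F$ are
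combinations of finitely many of them over
$\C[z_i^{\pm1},(z_i-z_j)^{-1}]$. No bound is needed if $B$ and $C'$ are
finitely generated. In particular, a germ satisfying the defining
identities continues along all paths.
\item In either degeneration $F$ has a convergent expansion
$\sum_\mu F_\mu$, where $F_\mu$ is $t^{\mu-w}$ times a polynomial in
$\log t$ and $\mu$ runs over a finite union of sets $h+\N$. This union
can be taken independent of all the vectors in case {\rm(ii)}, and also
in case {\rm(i)} if $B$ is finitely generated.
\item A formal series of the form in case {\rm(i)} that satisfies the
defining identities converges.
\end{enumerate}
\end{propo}
\pf Let $a\in\G$ have weight $d$ and let $k\ge1$.

If $w_i=a_{-k}\tilde w$, use the Ward identity for
$f=(\zeta-z_i)^{-k}(\zeta/z_i)^{d-1}$. This lowers $\sum\wt w_j$ and does
not raise the weight of $b$ or of $c'$. We call this move A. If
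$b=a[-k]\tilde b$ or $c'=a[-k]\tilde c$, use $f=\zeta^{d-1-k}$ or
$f=\zeta^{d-1+k}$, respectively. This lowers $\wt b+\wt c'$. We call this
move B. Induction on $\wt b+\wt c'$ and then on $\sum\wt w_j$ proves the
first assertion.

Now rewrite the moves in terms of the functions $t^wF$. In case (i):
\begin{itemize}
\item In move A at $z_p$, the terms acting on $w_p$ and $b$ have constant
coefficients, and all other terms are $O(t)$.
\item In move A at another point, the $j$th Taylor coefficient of $f$ at
$z_p$ is $O(t^{d-1-j})$, while $a_j$ raises weights by $d-1-j$. So the
coefficients are holomorphic at $t=0$.
\item Move B for $b$ has holomorphic coefficients for the same reason.
\end{itemize}
In case (ii), all coefficients in move A are holomorphic at $t=0$, and
those of the terms acting on $b$ and $c'$ are $O(t)$.

Thus, for bounded $b$ and $c'$ and for $w_i$ in fixed complements of the
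$C_1(A_i)$, the functions $t^wF$ satisfy a finite system
$t\,\partial_t-H-O(t)$ with holomorphic coefficients. The matrix $H$
acts only on the colliding vectors. All other $t^wF$ reduce to these with
holomorphic coefficients, and move B reduces $b$ to a fixed
finite-dimensional space when $B$ is finitely generated. The remaining
assertions follow from the theory of regular singular points. \epfv

We shall interchange such expansions freely. This is justified because a
function on a product of punctured discs with finite-dimensional
monodromy has a unique, absolutely convergent expansion in powers and
logarithms.

\subsection{Recovering the pairing}

From now through Section 5, $M$ is a nonzero $C_1$-cofinite module with
weights in one coset, and {\it $M'$ is finitely generated}. Let
\[
\Y(m,x)u=e^{xL(-1)}Y_M(u,-x)m\qquad(m\in M,\ u\in V).
\]
Let $\E=A_0(\Y)$ be the adjoint intertwining operator \cite{HLZ2}, of
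type $\binom{V}{M\,M'}$. Let $I(m\otimes s)=\E(m,1)s$ be the
corresponding $P(1)$-intertwining map, with components
$I_\ell(m\otimes s)\in V_{(\ell)}$. By the definition of the adjoint,
\begin{equation}\label{eps}
\varepsilon(v\otimes s):=\langle\one',I(v\otimes s)\rangle
=\langle s,e^{L(-1)}e^{L(1)}e^{\pi iL(0)}v\rangle .
\end{equation}

By Proposition \ref{ode}, $\langle m',\Y(v,z_1)\E(m,z_2)s\rangle$ is a
correlation function. For homogeneous vectors put
\begin{equation}\label{G}
G(z)=\langle m',\Y(v,z)I(m\otimes s)\rangle
=\sum_{\ell\ge0}g_\ell\,z^{\lev m'-\lev v-\ell}\qquad(|z|>1),
\end{equation}
where
\begin{equation}\label{gl}
g_\ell=\langle e^{L(1)}m',Y_M(I_\ell(m\otimes s),-1)v\rangle .
\end{equation}
Continue $G$ through the upper half-plane to $0<z<1$. Let
$\Phi_{m,m'}(v\otimes s)$ be the coefficient of
$z^{-\wt v-\wt s}(\log z)^0$ in the expansion at $0$.

\begin{propo}\label{zig}
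There are finitely many homogeneous $m_i\in M$ and $m_i'\in M'$ such that
$\varepsilon=\sum_i\Phi_{m_i,m_i'}$ on $M\otimes M'$.
\end{propo}

We first construct some auxiliary modules. We use the following form of
propagation of vacua (see \cite{Z}; for the module structure see
\cite{HLZ4} when $p=2$ and \cite{GZ} in general). Attach $M$ to each of
$p$ distinct points. Consider the functionals on $M^{\otimes p}$ that
kill the image of $\Delta(a,f)$ whenever $\wt a-1-\deg f$ is sufficiently
large. They form a weak $V$-module, in which the transposes of the
$\Delta(a,f)$ act as they would on a contragredient module by
(\ref{jac}). Each such functional extends uniquely, compatibly with the
Ward identities, when $V$ is attached to a further point with the vacuum
giving back the original functional.

Consider the multivalued holomorphic functions $\lambda(z)$ of $p$
distinct points of $\C$, with values in $(M^{\otimes p})^*$, that have
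finite depth and satisfy
$\partial_i\lambda=\lambda\circ L(-1)^{(i)}$. The action of $V$ commutes
with this connection. Let $\Lambda_p$ be the span of the generalized
$L(0)$-eigenvectors among these functions. The braid group $B_p$ acts on
$\Lambda_p$ by module automorphisms, through analytic continuation. It
also acts on correlation functions with all $A_i=M$; there we take
$z_1>\cdots>z_p>0$ as base point and braid in the right half-plane.

\begin{lemma}\label{Lambda}
The image of $\C[B_p]$ in $\End\Lambda_p$ has dimension at most
$\nu(M)^{2p}$. An element of $\C[B_p]$ that kills $\Lambda_p$ kills every
correlation function with $A_1=\cdots=A_p=M$.
\end{lemma}
\pf Let $\Omega\subset\Lambda_p$ be the subspace killed by the transposes
of all creating factors. Its elements kill the images of all
$\Delta(a,(\zeta-z_i)^{-k})$ with $a\in\G$ and $k\ge1$. By induction on
total weight they are determined by their values, at one point, on the
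$p$th tensor power of a complement of $C_1(M)$. So
$\dim\Omega\le\nu(M)^p$.

Each element of $\Lambda_p$ generates a lower bounded submodule, whose
lowest weight vectors lie in $\Omega$. Hence the weights of $\Lambda_p$
lie in finitely many sets $h+\N$. By induction on the weight, each weight
space is finite dimensional. Thus $\Lambda_p'$ is a module with
$\nu(\Lambda_p')=\dim\Omega$, and Proposition \ref{growth} gives the
bound.

For the second assertion, expand a correlation function $F$ as in
degeneration (ii), and regard $F_\mu$ as a function of $y_i=z_i-x$. Let
$f$ be homogeneous of degree $j$ in $\zeta-x$ and the $y_i$, with finite
poles only at the $z_i$. Near $0$ and $\infty$ it expands as
$\sum_{i\ge0}f_i(y)(\zeta-x)^{j-i}$, with $f_i$ homogeneous of degree
$i$. The Ward identity therefore expresses $F_\mu\circ\Delta(a,f)$
through components $F_{\mu-(\wt a-1-j)-i}$, $i\ge0$, evaluated on other
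vectors $c'$ and $b$. The lower bound on $\Re(\mu)$ is uniform in these
vectors, so $F_\mu$ has finite depth. It is a generalized
$L(0)$-eigenvector of weight $\mu$. Hence $F_\mu\in\Lambda_p$, and
passing to $F_\mu$ commutes with $B_p$. \epfv

\noindent{\it Proof of Proposition \ref{zig}}\hspace{2ex}
The argument just given, applied to degeneration (i), shows that the
$\Phi_{m,m'}$ have uniformly bounded depth. By Lemma \ref{nahm} they span
a finite-dimensional space. So it suffices to show that there is no
$\kappa\in M\otimes M'$ with $\varepsilon(\kappa)=1$ and
$\Phi_{m,m'}(\kappa)=0$ for all $m$ and $m'$. Suppose that there is one.

Let $c_1,\dots,c_{p-1}$ be the standard generators of $B_p$, oriented as
in the definition of $\Phi$. Put $\rho_j=c_{p-1}\cdots c_j$ and
$\rho_p=1$. Define $\Sigma_1=\{1\}$ and
$\Sigma_p=\bigcup_{j=1}^p\Sigma_{p-1}\rho_j$, a set of $p!$ braids. We
show by induction that they are linearly independent on $\Lambda_p$. This
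contradicts Lemma \ref{Lambda} for large $p$. The case $p=1$ holds
because $\Lambda_1\neq0$.

Given $\lambda\in\Lambda_{p-1}$, attach $V$ to $0$ and put
\[
F_\lambda(w_1,\dots,w_p,s)=\lambda(w_1,\dots,w_{p-1},\E(w_p,z_p)s).
\]
By Proposition \ref{ode} this converges. It is a correlation function
with $B=M'$ and $C'=\Lambda_{p-1}$, and
$\alpha F_\lambda=F_{\alpha\lambda}$ for $\alpha\in B_{p-1}$.

For a correlation function $F$ of this type, let $R(F)$ be the
coefficient of $z_p^{-\wt w_p-\wt s}(\log z_p)^0$ in degeneration (i),
evaluated linearly on $w_p\otimes s=\kappa$. The operation $R$ commutes
with $B_{p-1}$, and $R(F_\lambda)=\lambda$.

We claim that $R(c_{p-1}F_\lambda)=0$. When $z_{p-1}$ is close to $0$,
\[
\lambda(w_1,\dots,w_{p-1},u;z_1,\dots,z_{p-1})
=\lambda(w_1,\dots,w_{p-2},\Y(w_{p-1},z_{p-1})u;z_1,\dots,z_{p-2},0).
\]
For $u=\one$ this is Taylor's formula, and the general case follows from
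the Ward identities. So when $z_{p-1}$ and $z_p$ are both small,
$F_\lambda$ is $\lambda$ evaluated on the $\overline M$-valued function
$\Y(w_{p-1},z_{p-1})\E(w_p,z_p)s$. This identity can be continued
termwise along $c_{p-1}$. Applying $R$ to a term gives a function of
$z_{p-1}$ whose value and derivatives at $1$ are numbers
$\Phi_{m,m'}(\kappa)$. These vanish, which proves the claim.

Now suppose that $\sum_{j\le i}x_j\rho_j$ kills $\Lambda_p$, with each
$x_j$ in the span of $\Sigma_{p-1}$ and $x_i\ne0$. By Lemma \ref{Lambda}
it kills $\rho_i^{-1}F_\lambda$. For $j<i$, the braid relations give
\[
\rho_j\rho_i^{-1}=c_{i-1}^{-1}\cdots c_{p-2}^{-1}\rho_j
\in B_{p-1}\,c_{p-1}\,B_{p-1}.
\]
Applying $R$ therefore gives $x_i\lambda=0$ for all
$\lambda\in\Lambda_{p-1}$. This contradicts the induction hypothesis.
\epfv

\subsection{A quantitative uniqueness theorem}

Fix $h$ such that $M=M^{\le h}+C_1(M)$, such that $M'$ is spanned by
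raising words applied to $M'^{\le h}$, and such that the vectors in
Proposition \ref{zig} have level at most $h$.

\begin{lemma}\label{shid}
There are constants $T$ and $C$ such that, for large $n$ and all
homogeneous $m\in M^{\le h}$, $m'\in M'^{\le h}$, $v\in M^{\le n}$ and
$s\in M'^{\le n}$,
\[
|\Phi_{m,m'}(v\otimes s)|\le C^n\max_{\ell\le Tn}|g_\ell| .
\]
\end{lemma}
\pf By Proposition \ref{ode}, the functions (\ref{G}) span a finitely
generated torsion-free module over $\C[z^{\pm1},(z-1)^{-1}]$. Choose a
basis $b_1,\dots,b_q$ and write $G=\sum P_ib_i$.

On any fixed branch, $G$ has poles of order $O(n)$ at $0$, $1$ and
$\infty$, apart from logarithms. At $0$ and $1$ this is Proposition
\ref{ode}. At $\infty$ it is the same proposition for $z_2\to0$, combined
with homogeneity in $(z_1,z_2)$.

There are loops $\gamma_1,\dots,\gamma_q$ with
$\det(\gamma_jb_i)\not\equiv0$. Indeed, otherwise the linear relations
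satisfied by all branches of $(b_1,\dots,b_q)$ would have a basis in
reduced echelon form. Its coefficients would be single valued and of
moderate growth, hence rational, contradicting the independence of the
$b_i$.

By Cramer's rule, the $z^{An}(z-1)^{An}P_i$ are polynomials of degree at
most $3An$, for a constant $A\in\N$. Let $\|P\|$ be the largest absolute
value of their coefficients. Cramer's rule on a small disc also gives
\[
\|P\|\le C^n\sup_Q|G|
\]
for a fixed compact set $Q$ in the universal cover of
$\C\setminus\{0,1\}$. Conversely, $|G|\le C^n\|P\|$ on any fixed compact
set, and $|\Phi_{m,m'}(v\otimes s)|\le C^n\|P\|$ because the expansions
of the $b_i$ converge.

Put $g=\max_{\ell\le Tn}|g_\ell|$. Cauchy's estimate on $|z|=2$ gives
$|g_\ell|\le C^n2^\ell\|P\|$. So on a fixed disc in the region $4<|z|<5$
of the initial branch,
\[
|G|\le C^n(g+2^{-Tn}\|P\|).
\]
The two-constants theorem, on a fixed relatively compact domain
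containing this disc and $Q$, gives a $\theta>0$ such that
\[
\|P\|\le C^n\|P\|^{1-\theta}(g+2^{-Tn}\|P\|)^\theta .
\]
Thus $\|P\|\le C_1^n(g+2^{-Tn}\|P\|)$, with $C_1$ independent of $T$.
Choose $T$ with $2^T>2C_1$. \epfv

\section{Estimates for modes and for the intertwining map}

Fix $0<\eta<1$. For a large integer $n$ put
\[
S=n^{1+\eta},
\]
and write $\langle k\rangle=1+|k|$. Constants denoted by $C$ may change
from line to line, but never depend on $n$ or $\eta$. How large $n$ must
be may depend on $\eta$.

\subsection{Norms defined by words}

We treat two situations together.
\begin{enumerate}
\item[(I)] The module is $V$ or $M$. The {\it basic} factors are the
creating factors. The {\it base vectors} are $\one$, or a fixed
homogeneous basis of $M^{\le h}$. The degree of a base vector is its
level.
\item[(II)] The module is $M$, and we are given a homogeneous $v\in M$
with $a[k]v=0$ for all $a\in\G$ and $k\ge\wt a$. The basic factors are
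the $a[k]$ with $k<\wt a$. The only base vector is $v$, of degree $0$.
\end{enumerate}
A {\it monomial} is an expression $a^1[k_1]\cdots a^q[k_q]e$, with basic
factors and a base vector $e$. Its degree $D$ is $\sum\wt a^i+\deg e$,
and its {\it cost} is $S^D\prod\langle k_i\rangle^{-1}$. If it has level
$w$, then
\begin{equation}\label{index}
\sum|k_i|\le 2D+w ,
\end{equation}
because $\wt a^i-k_i>0$ and $\sum(\wt a^i-k_i)\le D+w$.

For homogeneous $x$, let $\|x\|_D\in[0,\infty]$ be the infimum of
$\sum|c_j|\,\mathrm{cost}(x_j)$ over all expressions $x=\sum c_jx_j$ by
monomials of the same level and of degree at most $D$. In situation (I)
the degree of a monomial never exceeds its level, and we simply write
$\|x\|$.

\begin{propo}\label{modes}
Fix $K$. For $n$ sufficiently large, independently of $v$, the following
holds. Let $D\le Kn$, let $x$ have level at most $Kn$, and let $a\in\G$
have weight $d$. Then
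\[
\|a[k]x\|_{D+d}\le S^d\|x\|_D .
\]
If $a\in\K$ and $a[k]$ is not basic, then
\[
\|a[k]x\|_{D+d}\le\langle k\rangle^{2\Gamma}S^dn^{-1}\|x\|_D .
\]
\end{propo}
\pf The first inequality is clear for basic factors. Let $H$ be a large
constant multiple of $n$. Write $\lesssim$ for an inequality up to a
constant times a power of $\log n$, depending only on the elements of $V$
involved and on $H/n$. For $x$ of level $w$ we prove
\begin{equation}\label{ann}
\sum_{a[k]\ \mathrm{not\ basic}}\|a[k]x\|_{D+d-1}\le S^d\|x\|_D
\qquad\mbox{if }w+\Gamma(D+d)\le H.
\end{equation}
At the same time we prove, for $u\in V_{(e)}$,
\begin{equation}\label{wiener}
\sum_k\|u[k]x\|_{D+e}\lesssim S^e\|x\|_D
\qquad\mbox{if }w+\Gamma(D+e)\le H,
\end{equation}
where the sum is over the $k$ with $w-k+\Gamma(D+e)\le H$. We use
induction on the total degree, which is $D+d$ in (\ref{ann}) and $D+e$ in
(\ref{wiener}). The conditions involving $H$ pass to every term below,
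since a basic factor lowers the level by less than $\Gamma$, and a
non-basic factor raises it by less than $\Gamma$ while lowering the total
degree.

{\it Step 1: {\rm(\ref{ann})} up to a given total degree implies
{\rm(\ref{wiener})} up to the same total degree.} We use induction on
$e$. The case $u=\one$ is trivial, so let $u=a_{-j}b$ with $a\in\G$ and
$j\geq1$. The Jacobi identity gives
\begin{equation}\label{normal}
u[k]=\sum_{a[l]\ \mathrm{basic}}p(l)\,a[l]\,b[k-l]
+\sum_{a[l]\ \mathrm{not\ basic}}p'(l)\,b[k-l]\,a[l]+\sum_iu^i[k].
\end{equation}
Here $p$ and $p'$ are $O(\langle l\rangle^{j-1})$, and the $u^i$ are
finitely many fixed vectors of weight less than $e$. They are absent in
situation (I). Only $|l|\le H$ contributes. Since
$\sum_{|l|\le H}\langle l\rangle^{-1}\lesssim1$, the first sum
contributes $\lesssim H^{j-1}S^{d+\wt b}\|x\|_D$ to (\ref{wiener}). By
(\ref{ann}), so does the second. As $H\le S$ and $e=d+j-1+\wt b$, this
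proves (\ref{wiener}).

{\it Step 2: {\rm(\ref{wiener})} for $e<2\Gamma$ and smaller total degree
implies {\rm(\ref{ann})}.} We may assume that $x$ is a monomial
$b^1[k_1]\cdots b^q[k_q]e_0$, and we need only consider $k\le w$. Move
$a[k]$ to the right, using
\begin{equation}\label{comm}
[a[k],b[l]]=\sum_{i\ge0}\binom{k+d-1}{i}(a_ib)[k+l],\qquad
\wt a_ib=d+\wt b-1-i.
\end{equation}
The binomial coefficient is $O(H^i)$. By (\ref{wiener}), the commutators
with $b^j[k_j]$, summed over $k$, contribute
$\lesssim\langle k_j\rangle S^{d-1}\mathrm{cost}(x)$. The term in which
$a[k]$ reaches $e_0$ is zero in situation (II). In situation (I) it
contributes at most $CS^{d-1}\mathrm{cost}(x)$, because $a[k]$ raises the
level of $e_0$ by at most $d-1$. By (\ref{index}) the total is
$\lesssim HS^{d-1}\mathrm{cost}(x)$. This is less than
$S^d\mathrm{cost}(x)$ for large $n$, and the induction is complete.

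From now on all levels and degrees are $O(n)$. Enlarging $H$, we may use
(\ref{ann}) and (\ref{wiener}) freely, and we omit the degree subscripts.

{\it Step 3: two bounds for single modes.} First,
\begin{equation}\label{single}
\|u[k]x\|\lesssim\langle k\rangle^{-1}S^{e}\|x\|\qquad(k\le0).
\end{equation}
For bounded $k$ this follows from (\ref{wiener}). In general use
(\ref{normal}) and induction on $e$. In the first sum, either
$|l|\ge|k|/2$ and $a[l]$ supplies the factor $\langle k\rangle^{-1}$, or
$k-l\le k/2$ and $b[k-l]$ supplies it. In the second sum $k-l<k+d$, so
$b[k-l]$ supplies it.

Second, for $u\in C_2(V)$ of weight $e$ and all $k$,
\begin{equation}\label{c2}
\|u[k]x\|\lesssim\langle\max(k,0)\rangle\,S^{e-1}\|x\|.
\end{equation}
Indeed, for $u=b_{-2}c$,
\[
-u[k]=\sum_{l\le-\wt b}(l+\wt b)\,b[l]\,c[k-l]
+\sum_{l>-\wt b}(l+\wt b)\,c[k-l]\,b[l].
\]
In the first sum, (\ref{single}) for $b$ absorbs the coefficient. In the
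second, the coefficient is $O(\langle\max(k,0)\rangle)$ if $l<k$. If
$l\ge k$, it is reduced to that size by (\ref{single}) for $c$. In both
sums, (\ref{wiener}) for the factor on the right controls the summation
over $l$.

{\it Step 4: $\K$-factors.} Repeat Step 2 for $a\in\K$ and a single $k$.
In (\ref{comm}) the terms with $i\ge1$ have weight at most $d+\wt b-2$,
and $a_0b\in C_2(V)$. By (\ref{wiener}) and (\ref{c2}), the commutator
with $b^j[k_j]$ contributes
$\lesssim\langle k\rangle^{2\Gamma}\langle k_j\rangle
S^{d-2}\mathrm{cost}(x)$. The total is
$\lesssim\langle k\rangle^{2\Gamma}S^{d-1}\mathrm{cost}(x)$, and the
logarithms are absorbed by $n^{-\eta}$. \epfv

\begin{rema}\label{words}{\rm
If $|X|=O(n)$, then $\prod\langle k_i\rangle\le C^n$. So, up to a factor
$C^n$, such a word multiplies norms by at most $S^{\deg X}n^{-c}$, where
$c$ is the number of its non-basic $\K$-factors. For the same reason, a
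monomial of degree and level $O(n)$ has cost at least $C^{-n}$ times $S$
raised to its degree.}
\end{rema}

\subsection{The intertwining map}

Fix any norm on $M'^{\le h}$. Let $c(X)$ denote the number of polar
$\K$-factors of a word $X$. The $L(0)$-bracket relation for
$P(1)$-intertwining maps \cite{HLZ3} reads
\begin{equation}\label{L0}
I_\ell(L(-1)m\otimes s)
=I_\ell\big((\ell-L(0)\otimes1-1\otimes L(0))(m\otimes s)\big).
\end{equation}

\begin{propo}\label{Ibound}
Fix $K$. There is a constant $C$ such that, for large $n$, all
$\ell\le Kn$, all words $X$ with $|X|\le Kn$, all base vectors $e$ of $M$
and all $s_0\in M'^{\le h}$,
\[
\|I_\ell(e\otimes Xs_0)\|\le n^{C\eta n}\,S^{\deg X}\,n^{-c(X)}\,\|s_0\| .
\]
\end{propo}
\pf All levels occurring in the proof are $O(n)$. For $a\in\G$ of weight
$d$ and $k\ge1$, formula (\ref{jac}) with $f=(\zeta-1)^{-k}\zeta^{d-1}$
gives
\begin{align}\label{peel}
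I(a_{-k}m\otimes s)={}&\sum_{j\ge0}\binom{k+j-1}{j}
\Big(a[-k-j]\,I(m\otimes s)-(-1)^kI(m\otimes a[j]s)\Big)\notag\\
&-\sum_{j=1}^{d-1}\binom{d-1}{j}I(a_{j-k}m\otimes s).
\end{align}
The level of the vector in $M$ decreases in every term, and $a[j]$
preserves $M'^{\le h}$.

{\it Step 1: base vectors.} Let $x_\ell$ be the largest value of
$\|I_\ell(e\otimes s)\|/S^{\lev e}$, over base vectors $e$ and unit
vectors $s\in M'^{\le h}$. Reduce $L(-1)e$ in (\ref{L0}) to base vectors
by (\ref{peel}). The terms with no factor acting on $V$ give a fixed
operator $H$ on $M^{\le h}\otimes M'^{\le h}$, and we obtain
\[
I_\ell\big((\ell-H)(e\otimes s)\big)
=\sum_{i\ge1}\sum c_{Y,e',s'}\,Y\,I_{\ell-i}(e'\otimes s').
\]
Here $H$ raises the level of the first tensor factor by at most one. The
word $Y$ raises weights by $i$, we have $\deg Y+\lev e'\le\lev e+1$, and
for each $i$ the coefficients have total size at most $C^i$.

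For $\ell$ larger than a constant, the block of $(\ell-H)^{-1}$ raising
that level by $j\ge0$ is $O(\ell^{-1-j})$, and the other blocks are
$O(\ell^{-1})$. So Proposition \ref{modes} gives
\[
x_\ell\le C(S/\ell)^{h+1}\sum_{i\ge1}C^ix_{\ell-i}.
\]
For bounded $\ell$, $x_\ell$ is at most a power of $S$. Hence
$x_\ell\le S^CC^\ell(S^\ell/\ell!)^{h+1}$. For $\ell=O(n)$ this is at most
$\beta:=n^{C\eta n}$.

{\it Step 2: general vectors of $M$.} For a sufficiently large constant
$C_1$, and for $s\in M'^{\le h}$,
\begin{equation}\label{Im}
\|I_\ell(m\otimes s)\|\le C_1^{\lev m+\ell}\,\beta\,\|m\|\,\|s\| .
\end{equation}
We prove this by induction on $\lev m$, applying (\ref{peel}) to a
monomial. In the first line of (\ref{peel}), the removed factor had cost
$S^d/\langle k+d-1\rangle$, and the new factor has norm at most $CS^d$.
The coefficient is at most $2^{k+j}$. The quantity $\lev m+\ell$ drops by
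at least $k+j$ in the terms acting on $V$, and by at least $k$ in the
others, where $j\le h$. In the second line, $\|a_{j-k}m\|$ is at most $C$
times the cost of the original monomial, and the level drops by $j\geq1$.
So the induction closes when $C_1$ is large.

{\it Step 3: words.} Apply
\[
I(m\otimes a_js)=a_jI(m\otimes s)
-\sum_{i\ge0}\binom ji I(a_im\otimes s)
\]
to each factor of $X$. This writes $I_\ell(e\otimes Xs_0)$ as a
combination of terms $X_1I_{\ell'}(X_2e\otimes s_0)$, where $X_1$ is a
subword of $X$ and $X_2$ is a polar word in the remaining generators.
Since $X_2e$ has nonnegative level, the indices $i$ have sum $O(n)$. As
$|\binom ji|\le2^{|j|+i}$, the coefficients have total size at most
$C^n$. Every polar factor of $X$ gives a polar factor of $X_1$ or of
$X_2$. Now use Remark \ref{words} on $V$ and on $M$, together with
(\ref{Im}). \epfv

\section{The contragredient module}

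\begin{theo}\label{key}
Let $V$ be relatively quasi-lisse. If $M$ is $C_1$-cofinite and $M'$ is
finitely generated, then $M'$ is $C_1$-cofinite.
\end{theo}
\pf Passing to direct summands, we may assume that the weights of $M$ lie
in one coset. Suppose that $M'$ is not $C_1$-cofinite. Then for
arbitrarily large $n$ there is a nonzero $v\in M$ of level $n$ that
annihilates $C_1(M')$. Equivalently,
\[
a[k]v=0\qquad(a\in\G,\ k\ge\wt a),
\]
so that we are in situation (II) of Section 4.

Put $r=1-1/\Gamma$, and choose $0<\delta<1$ with $r(1+5\delta)<1$. Take
$N$ from Lemma \ref{null} and $T\geq1$ from Lemma \ref{shid}. Put
$K_0=3T+\Gamma+3$ and
\[
L=\lfloor\delta n/2N\rfloor .
\]
The number $\eta$ will be chosen at the end.

{\it Step 1: the size of $v$.} Let $c^-(X)$ be the number of $\K$-factors
$a[k]$ of $X$ with $k<\wt a$. Define
\[
|v|=\max\frac{|\langle s_0,Xv\rangle|}{S^{\deg X}\,n^{-c^-(X)/2}},
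\]
where $s_0$ runs over a fixed homogeneous basis of $M'^{\le h}$, and $X$
runs over the words with $|X|\le K_0n$. The level-$n$ subspace of $M'$ is
spanned by raising words of size at most $(\Gamma+1)n$ applied to this
basis. So $|v|>0$.

Let $X_0$ and $s_0$ attain the maximum. Let $X_0^\dagger$ be the
transposed word, and put $\tilde s=X_0^\dagger s_0$. Then $\tilde s$ has
level $n$. Moreover $c(X_0^\dagger)=c^-(X_0)$, so that
\begin{equation}\label{norming}
S^{\deg X_0}\,n^{-c(X_0^\dagger)}\,|v|\le|\langle\tilde s,v\rangle|\neq0 .
\end{equation}

{\it Step 2: the action of $V$ on $v$.} For one of the vectors $m'=m_i'$
of Proposition \ref{zig}, put
$\psi(u)=\langle e^{L(1)}m',Y_M(u,-1)v\rangle$. Let $Y$ be a creating
word such that $Y\one$ has weight at most $Tn$, and suppose that $Y$ has
$j$ $\K$-factors. We claim that
\begin{gather}
\psi(Y\one)=0\qquad\mbox{if }r\deg Y<n-h,\label{zero}\\
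|\psi(Y\one)|\le C^n\,S^{\deg Y}\,n^{-j/4}\,|v| .\label{psi}
\end{gather}

Expand the vertex operator of $Y\one$ as a normally ordered product. This
expresses $\psi(Y\one)$ through numbers $\langle s',Xv\rangle$, with $s'$
in our basis of $M'^{\le h}$ and with $X$ a word in the same generators
as $Y$. The creating factors of $X$ stand on the left and raise the level
by at most $h$ in total. Hence $|X|\le K_0n$, and the binomial
coefficients that occur have total size at most $C^n$.

By Proposition \ref{modes} in situation (II), $Xv$ is a combination of
monomials $X'v$ with $\deg X'\le\deg Y$. A basic factor $a[k]$ has
$k\le\wt a-1\le r\,\wt a$. So $X'$ lowers the level by at most
$r\deg Y$, which proves (\ref{zero}).

For (\ref{psi}) we have two bounds. By the definition of $|v|$,
\[
|\langle s',Xv\rangle|\le S^{\deg Y}n^{-c^-(X)/2}\,|v| .
\]
On the other hand, $X$ has $j-c^-(X)$ non-basic $\K$-factors, and the
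words $X'$ have size at most $K_0n$ by (\ref{index}). So Remark
\ref{words} gives
\[
|\langle s',Xv\rangle|\le C^nS^{\deg Y}n^{-(j-c^-(X))}\,|v| .
\]
The geometric mean of these two bounds gives (\ref{psi}).

{\it Step 3: the Taylor coefficients.} Let $s=Xs_1$ have level at most
$n$, where $|X|\le(K_0+3)n$ and $s_1\in M'^{\le h}$ is homogeneous of
norm $O(1)$. We claim that, for every base vector $e$ of $M$ and every
$\ell\le Tn$,
\begin{equation}\label{small}
|\psi(I_\ell(e\otimes s))|
\le n^{C\eta n-L/4}\,S^{\deg X}\,n^{-c(X)}\,|v| .
\end{equation}

We rewrite $I_\ell(e\otimes s)$ in $L$ rounds. After each round it is a
combination of terms
\begin{equation}\label{term}
Y_1\,I_{\ell'}(e'\otimes Y_2Xs_2),
\end{equation}
where $Y_1$ is a creating word, $Y_2$ is a polar word, $e'$ is a base
vector and $s_2\in M'^{\le h}$ has the level of $s_1$. Throughout we
shall have $\deg Y_1+\deg Y_2\le h+NL\le\delta n$.

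Suppose that $\ell'\le(1+3\delta)n$. Then (\ref{term}) is a combination
of monomials of degree at most $(1+4\delta)n$. It is killed by $\psi$, by
(\ref{zero}), and we discard it.

Otherwise $\ell'$ exceeds the level of $Y_2Xs_2$ by at least $2\delta n$.
Iterating (\ref{L0}) gives
\[
I_{\ell'}\circ(L(-1)^N\otimes1)=I_{\ell'}\circ\prod_{i=0}^{N-1}
(\ell'-i-L(0)\otimes1-1\otimes L(0)).
\]
We can invert the product on $e'\otimes Y_2Xs_2$. The inverse is a
polynomial in the nilpotent parts of the two operators $L(0)$, with
coefficients $O(n^{-N})$. These nilpotent parts are module endomorphisms,
so they act only on $e'$ and $s_2$, and they preserve levels.

Next expand $L(-1)^Ne'$ by Lemma \ref{null}. Remove the resulting
creating factors using (\ref{jac}) with $f=(\zeta-1)^{-k}$, that is,
\[
I(a_{-k}m\otimes s')=\sum_{j\ge0}\binom{k+j-1}{j}
\Big(a_{-k-j}\,I(m\otimes s')-(-1)^kI(m\otimes a_js')\Big).
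\]
Each factor joins either $Y_1$ or $Y_2$, with the same generator. This
completes one round.

A round increases $\deg Y_1+\deg Y_2+\lev e'$ by at most $N$. Either it
increases this quantity by at most $N-1$, or it adds a $\K$-factor to
$Y_1$ or $Y_2$. So after $L$ rounds each surviving term satisfies, for
some $L'\le L$,
\[
\deg Y_1+\deg Y_2\le h+NL-L',
\]
and $Y_1$ and $Y_2$ together have at least $L-L'$ $\K$-factors. The
indices $j$ used along the way have sum $O(n)$, because $\ell'$ and the
level of $Y_2Xs_2$ are nonnegative. Therefore the coefficients of the
surviving terms have total size at most $C^nn^{-NL}$.

Apply Proposition \ref{Ibound} to $I_{\ell'}(e'\otimes Y_2Xs_2)$. Write
this vector as a combination of monomials, put $Y_1$ in front of each,
and apply (\ref{psi}). We obtain the bound
\[
n^{C\eta n}\,n^{-NL}\,S^{h+NL-L'}\,n^{-(L-L')/4}\cdot
S^{\deg X}\,n^{-c(X)}\,|v| .
\]
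Since $S=n^{1+\eta}$, this proves (\ref{small}).

{\it Step 4: the contradiction.} Put
\[
s=e^{-L(1)}e^{-\pi iL(0)}\tilde s
=\sum_{j=0}^n\frac{(-1)^j}{j!}\,L(1)^jX_0^\dagger s_1 ,
\]
where $s_1\in M'^{\le h}$ is homogeneous of norm $O(1)$. Since $\tilde s$
and $v$ both have level $n$, (\ref{eps}) gives
$\varepsilon(v\otimes s)=\langle\tilde s,v\rangle$.

The operator $L(1)=\omega[1]$ is a polar $\K$-factor of degree $2$. Apply
Proposition \ref{zig}, Lemma \ref{shid}, (\ref{gl}) and (\ref{small}) to
each homogeneous component of $s$, and then use (\ref{norming}). We get
\[
|\langle\tilde s,v\rangle|\le n^{C\eta n-L/4}
\sum_{j=0}^n\frac{(S^2/n)^j}{j!}\;|\langle\tilde s,v\rangle|
\le n^{C'\eta n-L/4}\,|\langle\tilde s,v\rangle| ,
\]
with $C'$ independent of $\eta$ and $n$. Choose $\eta$ so that
$C'\eta<\delta/16N$. For large $n$ the exponent is negative, which
contradicts $\langle\tilde s,v\rangle\ne0$. \epfv

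\section{Finite length and rigidity}

We now remove the assumption that $M'$ is finitely generated, and
complete the proof of Theorem \ref{main}. In this section $V$ is
relatively quasi-lisse.

\begin{lemma}\label{length}
If $M$ and $M'$ are $C_1$-cofinite, then $M$ has length at most
$3\nu(M)^2$.
\end{lemma}
\pf Let $M=M_0\supsetneq M_1\supsetneq\cdots\supsetneq M_J$ be submodules.
Define $\E$ and $\varepsilon$ as in Section 3.2. By (\ref{eps}) we can
choose $m_j\in M_{j-1}$ and $m_j'\in M_j^\perp$ with
$\varepsilon(m_j\otimes m_j')\ne0$. For $i>j$ we have
$\E(m_i,x)m_j'=0$.

Let $\mathrm{w}:M^{\boxtimes J}\boxtimes M'^{\boxtimes J}\to V$ be a
braid followed by $J$ evaluation morphisms. For each permutation $\pi$
choose a braid $\sigma_\pi\in\End M^{\boxtimes J}$, in such a way that the
correlation function of $\mathrm{w}\circ(\sigma_\pi\boxtimes1)$ on our
vectors is an analytic continuation of
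\[
\big\langle\one',Y(\E(m_{\pi(1)},x_1)m_1',y_1)\cdots
Y(\E(m_{\pi(J)},x_J)m_J',y_J)\one\big\rangle .
\]
This function vanishes unless $\pi(j)\le j$ for all $j$, that is, unless
$\pi=1$. For $\pi=1$ it is nonzero. Permuting the positions of the $m_j$,
we conclude that the $\sigma_\pi$ are linearly independent. By
Proposition \ref{growth},
\[
J!\le\nu(M^{\boxtimes J})^2\le\nu(M)^{2J}.
\]
Since $J!\geq(J/3)^J$, we get $J\le3\nu(M)^2$. \epfv

\noindent{\it Proof of Theorem \ref{main}}\hspace{2ex}
Let $M$ be $C_1$-cofinite. A finitely generated submodule $W$ of $M'$ is
the contragredient of $M/W^\perp$, and $\nu(M/W^\perp)\le\nu(M)$. By
Theorem \ref{key} and Lemma \ref{length}, $W$ has length at most
$3\nu(M)^2$. This bound does not depend on $W$. So $M'$ has finite
length, and in particular it is finitely generated. By Theorem \ref{key}
it is $C_1$-cofinite.

A submodule $U$ of $M$ is the contragredient of the $C_1$-cofinite module
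$M'/U^\perp$, so it is $C_1$-cofinite too. This proves the first two
assertions, and it shows that $\mathcal C$ is abelian.

Rigidity now follows from McRae's theorem \cite{Mc}. For completeness we
deduce it from Proposition \ref{zig}, suppressing associativity
isomorphisms. We may assume that the weights of $M$ lie in one coset. Let
$e:M'\boxtimes M\to V$ be the evaluation morphism. It is nondegenerate: a
morphism into $M$ or $M'$ is determined by its pairing under $e$.

Put $P=M\boxtimes M'$. After braiding $M'$ past $P$, the morphism
$e\boxtimes e:M'\boxtimes P\boxtimes M\to V$ gives a morphism
\[
\beta:P\to(M'\boxtimes M)'.
\]
Up to twists, its correlation function is the function $G$ of (\ref{G})
expanded at $z=0$. Proposition \ref{zig} therefore says that $e$ vanishes
on the annihilator of the image of $\beta$. Equivalently, this image
contains the copy $e'(V)$ of $V$.

Let $U\subset P$ be the preimage of $e'(V)$, let $\pi:U\to V$ be the
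induced surjection, and let $R=\ker\beta=\ker\pi$. By nondegeneracy,
$1\boxtimes e:U\boxtimes M\to M$ equals $\pi\boxtimes1$, and
$e\boxtimes1:M'\boxtimes R\to M'$ is zero. Consider the composition
\[
U\boxtimes R\longrightarrow M\boxtimes M'\boxtimes M\boxtimes M'
\xrightarrow{\,1\boxtimes e\boxtimes1\,}P .
\]
By the first identity its image is $R$. By the second it is zero. So
$R=0$, and $\pi^{-1}:V\to P$ is a coevaluation satisfying one zigzag
identity. The other identity follows from the nondegeneracy of $e$.

Thus $M'$ is a dual of $M$, and it is a two-sided dual because
$\mathcal C$ is braided. The twist $e^{2\pi iL(0)}$ commutes with taking
contragredients, so $\mathcal C$ is a ribbon category. \epfv

\end{document}
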